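\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\aaa}{\mathfrak a}\newcommand{\bb}{\mathfrak b}\newcommand{\z}{\mathfrak z}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\lie}{\mathfrak l}
\newcommand{\F}{\mathcal F}\newcommand{\LL}{\mathcal L}\newcommand{\CC}{\mathcal C}\newcommand{\KK}{\mathcal K}
\newcommand{\rk}{\operatorname{rank}_{\R}}\newcommand{\cd}{\operatorname{cd}}
\newcommand{\SO}{\mathrm{SO}}

\title[Product structure and arithmeticity of compact quotients]{Product structure and arithmeticity of compact quotients of reductive homogeneous spaces}
\author{Claude}
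\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a real reductive Lie group, $H$ a closed reductive subgroup, and $r$ the difference of their real ranks. We prove that any discrete subgroup $\Gamma$ of $G$ acting properly and cocompactly on $G/H$ is virtually a direct product of a free abelian group, of word hyperbolic groups, and of irreducible uniform lattices of higher rank. The ranks of the factors add up to $r$, each hyperbolic factor counting for one. For $r\geq 2$ we deduce that $\Gamma$ is standard and arithmetic whenever $G$ is simple, and whenever $\Gamma$ does not virtually split as a direct product. In particular, for simple $G$ and noncompact $H$, compact quotients by Zariski-dense groups can exist only when $r=1$.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a real reductive linear Lie group, by which we mean a finite-index subgroup of the real points of a connected reductive algebraic group. Let $H$ be a closed reductive subgroup, \textit{i.e.}, a closed subgroup with finitely many components which is stable under a Cartan involution. A discrete subgroup $\Gamma$ of $G$ acting properly and cocompactly on $G/H$ defines a \emph{compact quotient} of $G/H$. The quotient, or the group $\Gamma$, is \emph{standard} if $\Gamma$ is a uniform lattice in a closed reductive subgroup acting properly on $G/H$.

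A conjecture of Kobayashi (see \cite{KY}) predicts that a space with compact quotients has standard ones. Here we study two finer questions: which groups $\Gamma$ can occur, and when is $\Gamma$ itself forced to be standard? The answers depend on the \emph{corank}
$$r=\rk(G)-\rk(H).$$

\subsection{The structure of compact quotients}

For $r=0$ the group $\Gamma$ is finite \cite{Ko1}. For $r=1$ there is real flexibility. Kassel \cite{Ka2} deformed standard quotients of $\SO(2n,2)/\mathrm U(n,1)$ into Zariski-dense ones, and the same spaces have compact quotients by groups that are not isomorphic to lattices \cite{MST}. Kassel and Tholozan \cite{KT}, extending \cite{GGKW}, proved that for $r=1$ the group $\Gamma$ is always word hyperbolic.

Much less was known for $r\geq 2$. There are strong obstructions to existence, most recently those of \cite{KMT}. As noted in \cite{Ka2}, Margulis superrigidity prevents the deformation of quotients by irreducible lattices of higher rank. But superrigidity says nothing about a group that is not already known to be a lattice. To our knowledge, the only higher-corank description of all compact quotients for noncompact $H$ concerned group manifolds of type $A_2$ \cite{KT}. Our main result applies to every $G/H$.

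\begin{theo}\label{main}
Let $G$ be a real reductive linear Lie group, $H$ a closed reductive subgroup, and $\Gamma$ a discrete subgroup of $G$ acting properly and cocompactly on $G/H$. Then a finite-index subgroup of $\Gamma$ is isomorphic to
$$\Z^j\times\Gamma_1\times\dots\times\Gamma_s\times\Lambda_1\times\dots\times\Lambda_t,$$
where each $\Gamma_i$ is a nonelementary word hyperbolic group, each $\Lambda_i$ is an irreducible uniform lattice in a semisimple linear group of real rank $r_i\geq 2$, and
$$j+s+r_1+\dots+r_t=\rk(G)-\rk(H).$$
\end{theo}

The $\Lambda_i$ are arithmetic by \cite{Mar}. All three kinds of factors occur, as one sees by taking products of known examples. Theorem~\ref{main} yields the following global rigidity statement.

\begin{theo}\label{standard}
In the setting of Theorem~\ref{main}, assume that $r\geq 2$ and that one of the following holds:
\begin{enumerate}
\item $\Gamma$ is not virtually a direct product of two infinite groups;
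\item the Lie algebra of $G$ is simple.
\end{enumerate}
Then $\Gamma$ is standard. More precisely, its Zariski closure in $G$ is semisimple of real rank $r$, acts properly on $G/H$, and contains $\Gamma$ as an irreducible arithmetic uniform lattice.
\end{theo}

For instance, the spaces $\SO(4n,4)/\mathrm{Sp}(n,1)$, $\SO(8,8)/\mathrm{Spin}(8,1)$, and $\SO(8,\C)/\SO(7,1)$ have standard compact quotients \cite{KY}, and by Theorem~\ref{standard} they have no others. We also see that the Zariski-dense quotients of \cite{Ka2} have no analogue in higher corank.

\begin{coro}\label{dense}
If $G$ is simple, $H$ is noncompact, and $G/H$ has a compact quotient by a Zariski-dense subgroup of $G$, then $r=1$. If $G_0$ is simple of real rank $\geq 3$, then no Zariski-dense discrete subgroup of $G_0\times G_0$ acts properly and cocompactly on $G_0$ by left and right multiplication.
\end{coro}

We do not address the existence problem in corank one, which includes that of compact pseudo-Riemannian space forms.

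\subsection{The position of $\Gamma$ in its Zariski closure}

For a reductive group $L$, let $\overline L$ denote the product of the noncompact simple factors of its adjoint group. We shall reduce Theorem~\ref{main} to the following more precise result.

\begin{theo}\label{precise}
In the setting of Theorem~\ref{main}, assume that the Zariski closure $L$ of $\Gamma$ is reductive and Zariski-connected. Let $\overline\Gamma$ be the image of $\Gamma$ in $\overline L$. There is a decomposition $\overline L=S_1\times\dots\times S_s\times S'_1\times\dots\times S'_t$ such that
\begin{enumerate}
\item each $\overline\Gamma\cap S_i$ is word hyperbolic and is an Anosov subgroup of $S_i$;
\item each $\overline\Gamma\cap S'_i$ is an irreducible uniform lattice of $S'_i$, and $\rk(S'_i)\geq 2$;
\item the product of these groups has finite index in $\overline\Gamma$;
\item the kernel of $\Gamma\to\overline\Gamma$ is virtually $\Z^j$, where $j+s+\sum_i\rk(S'_i)=r$.
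\end{enumerate}
\end{theo}

\subsection{A counting estimate for the Cartan projection}

Every compact quotient of $G/H$ gives a compact quotient of $G$ by a subgroup of $G\times G$, acting by $(\gamma_1,\gamma_2)\cdot g=\gamma_1g\gamma_2^{-1}$. For such actions, cocompactness translates into a sharp count. Let $\mu:G\to\aaa^+$ be a Cartan projection and $\rho$ the half sum of the positive restricted roots, with multiplicities. Write $a^+$ for the dominant Weyl conjugate of $a\in\aaa$. For $\gamma=(\gamma_1,\gamma_2)$ set
$$\delta(\gamma)=\mu(\gamma_1)-\mu(\gamma_2),\qquad \Phi(\gamma)=\rho\big(\mu(\gamma_1)+\mu(\gamma_2)+\delta(\gamma)^+\big).$$

\begin{theo}\label{count}
Let $\Gamma$ be a discrete subgroup of $G\times G$ acting properly and cocompactly on $G$. For every large enough $R$ there is $C\geq 1$ such that, for all $u\in\aaa^+$,
$$C^{-1}\leq\sum_{\gamma\in\Gamma,\ \Vert\delta(\gamma)^+-u\Vert\leq R}e^{-\Phi(\gamma)}\leq C.$$
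\end{theo}

\subsection{Ideas of proofs}

After some reductions in Section~\ref{prelim}, we prove Theorem~\ref{count} in Section~\ref{counting}. It says that a Poincar\'e series of $\Gamma$ diverges like the volume of a Euclidean space whose dimension is the corank. In Section~\ref{conformal} we use this series to construct Patterson--Sullivan measures, in the sense of Quint \cite{Qu1}, on the full flag variety of the Zariski closure $L$.

The associated Bowen--Margulis--Sullivan measure on $\Gamma\backslash L$ is infinite in general. In Section~\ref{returns} we show that a typical Cartan orbit nevertheless returns to compact sets with positive density along a fixed linear subspace $E$, whose dimension is the corank. The sharpness theorem of Kassel and Tholozan \cite{KT} is used throughout.

When $\dim E\geq 2$, we can follow $E$ until it meets a wall of the Weyl chamber. In Section~\ref{walls} a Hopf argument along this wall shows that the Patterson--Sullivan measures either split as products or are invariant under rotations in the direction of a root. In Section~\ref{product} we pass from the splitting of the measures to that of the group. Section~\ref{application} contains the proofs of Theorem~\ref{standard} and Corollary~\ref{dense}.

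The closest earlier results on the dynamical side are the rigidity theorems of Kleiner--Leeb \cite{KL} and Quint \cite{Qu2} for convex cocompact groups, and that of Fr\k aczyk--Lee \cite{FL} for groups with a \emph{finite} Bowen--Margulis--Sullivan measure. In the latter setting $E$ is the whole Cartan subspace. The use of singular directions to obtain product structures comes from measure rigidity \cite{EK}, and our way of staying on a wall is a variant of the synchronizing time change of \cite{KKR}. Holonomy groups of residues appear in \cite{KL}, and shadows are used to study directional recurrence in \cite{BLLO}.

\section{Cartan projections, limit cones, and shadows}\label{prelim}

In this section we fix notation, state the known results that we need, and make two reductions. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Notation}

Let $L$ be the group of real points of a connected reductive algebraic group. Fix a Cartan decomposition $L=Ke^{\aaa^+}K$, with Cartan projection $\mu$, Weyl group $W$, set of simple restricted roots $\Delta$, opposition involution $\iota$, and a $W$-invariant Euclidean norm on $\aaa$. Recall that
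$$\Vert\mu(hgh')-\mu(g)\Vert\leq\Vert\mu(h)\Vert+\Vert\mu(h')\Vert.$$
Let $P=MAN$ and $P^-=MAN^-$ be the standard opposite minimal parabolic subgroups. For $\theta\subset\Delta$, let $\aaa_\theta=\bigcap_{\beta\in\theta}\ker\beta$ and let $L_\theta$ be its centralizer. Let $P_\theta=L_\theta N_\theta$ and $P_\theta^-=L_\theta N_\theta^-$ be the corresponding parabolic subgroups. Thus $\theta$ lists the roots of the Levi factor, and $P_\emptyset=P$. Set $\F_\theta=L/P_\theta$ and $\F=L/P$.

Let $\z=\aaa_\Delta$ be the central part of $\aaa$. We write $p$ both for $L\to\overline L$ and for the orthogonal projection $\aaa\to\z^\perp$. If $\Gamma$ is discrete and Zariski-dense in a Zariski-connected real algebraic group, then its image modulo the radical is discrete, by Auslander's theorem (\cite{Rag}, Th.~8.24). In particular $\overline\Gamma=p(\Gamma)$ is discrete when $\Gamma$ is discrete and Zariski-dense in $L$.

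Suppose moreover that $\Gamma$ is finitely generated and torsion-free. The $\z$-component of $\mu$ is a homomorphism $\Gamma\to\z$, which maps $\Gamma\cap\ker p$ isomorphically onto a discrete group $\Z^j$. Its image is a finitely generated abelian group, so a finite-index subgroup of $\Gamma$ retracts onto $\Z^j$. Hence
\begin{equation}\label{split}
\Gamma\text{ is virtually isomorphic to }\Z^j\times\overline\Gamma.
\end{equation}

\subsection{Limit cones and sharpness}\label{facts}

The \emph{limit cone} $\LL\subset\aaa^+$ of a subgroup $\Gamma$ is the asymptotic cone of $\mu(\Gamma)$. We use the following results.
\begin{itemize}
\item If $\Gamma$ is Zariski-dense in $L$, it contains loxodromic elements. Its limit cone is convex and $\iota$-invariant, and is the closed cone generated by the Jordan projections $\lambda(\gamma)=\lim\mu(\gamma^n)/n$ \cite{Be2}.
\item A closed subgroup of $G$ whose limit cone meets that of $H$ only at $0$ acts properly on $G/H$ \cite{Be1,Ko2}.
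\item Let $K_G\supset K_H$ be maximal compact subgroups of $G\supset H$. A torsion-free discrete group acting properly on $G/H$ has real cohomological dimension $\cd\Gamma\leq\dim G/H-\dim K_G/K_H$, with equality exactly when the action is cocompact \cite{Ko1}.
\item (Sharpness \cite{KT}.) If a discrete group $\Gamma$ acts properly and cocompactly on $G/H$, then it is finitely generated and $d(\mu(\gamma),\mu(H))\geq c|\gamma|-C$ for all $\gamma\in\Gamma$, where $|\cdot|$ is a word length. In particular $\Gamma$ is quasi-isometrically embedded.
\item If a finitely generated subgroup of a semisimple group satisfies $\alpha(\mu(\gamma))\geq c|\gamma|-C$ for some simple root $\alpha$, then it is word hyperbolic and Anosov \cite{KLP}.
\end{itemize}

\subsection{Conformal measures and shadows}

Let $\overline X$ be the maximal Satake compactification of the symmetric space of $\overline L$, with base point $o$ (see \cite{GJT}). It is the disjoint union of the orbits $X_\theta=L\xi_\theta$, for $\theta\subset\Delta$. Here $\xi_\theta$ is the limit of $e^ao$ when $a\in\aaa_\theta$ and $\beta(a)\to+\infty$ for all $\beta\notin\theta$. We have $X_\emptyset=\F$.

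Any $\xi\in X_\theta$ can be written $k\ell\xi_\theta$ with $k\in K$ and $\ell$ in the derived group of $L_\theta$. The product $k\ell$ is unique modulo $K\cap L_\theta$. We set
$$y(\xi)=kP_\theta\in\F_\theta,\qquad|\xi|=\Vert\mu(\ell)\Vert.$$
The cocycle $\sigma(g,ho)=\mu(gh)-\mu(h)$ extends continuously to $L\times\overline X$, and on $\F$ it is the Iwasawa cocycle.

Given $J\in\aaa^*$, the group $L$ acts on finite measures on $\overline X$ by
$$g\star\nu=g_*\big(e^{-J(\sigma(g,\cdot))}\nu\big).$$
A measure fixed by $\Gamma$ for this action is called \emph{$J$-conformal}.

Fix $\theta\subset\Delta$, a number $R$, and a compact set $U\subset N_\theta^-$. Let $\gamma=ke^ak'$ be a Cartan decomposition with $\beta(a)\leq R$ for all $\beta\in\theta$. The \emph{shadow} of $\gamma$ is $O(\gamma)=ke^aUP_\theta\subset\F_\theta$.

\begin{lem}\label{shadow}
The following hold uniformly in such elements $\gamma$.
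\begin{enumerate}
\item If $k_1\in K$ and $k_1P_\theta\in O(\gamma)$, then $\gamma^{-1}k_1e^a$ is bounded. The diameter of $O(\gamma)$ tends to $0$ when $\beta(a)\to\infty$ for all $\beta\notin\theta$.
\item Let $\Gamma$ be Zariski-dense and let $\nu\neq 0$ be a $J$-conformal measure carried by $X_\theta$. If $U$ is large enough, there are $c,D_0>0$ such that for $\gamma\in\Gamma$,
$$\nu\{\xi:\ y(\xi)\in O(\gamma),\ |\xi|\leq D_0\}\geq c\,e^{-J(a)}.$$
If $\theta\neq\emptyset$, then for every $D$ there is also $c_D>0$ such that
$$\nu\{\xi:\ y(\xi)\in O(\gamma),\ |\xi|>D\}\geq c_D\,e^{-J(a)}.$$
\end{enumerate}
\end{lem}

\begin{proof}
The vector $a$ is at bounded distance from its projection $a'$ to $\aaa_\theta$. For $u\in U$, the element $u'=e^aue^{-a}$ is bounded, and tends to $1$ when the roots outside $\theta$ tend to infinity. If $k_1P_\theta=ku'P_\theta$, then $k_1=ku'q$ with $q\in P_\theta$ bounded, and $k_1e^a=ke^au(e^{-a}qe^a)$. This proves (1).

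The element $\gamma k'^{-1}u$ is a bounded element times $e^{a'}$. Moreover $e^{a'}$ fixes every point of $X_\theta$ above $P_\theta$, with cocycle $a'$. So if $y(\xi)\in k'^{-1}UP_\theta$, then
$$\sigma(\gamma,\xi)=a+O(1),\qquad|\gamma\xi|=|\xi|+O(1).$$
The support of $\nu$ in $\overline X$ is $\Gamma$-invariant. Applying powers of a loxodromic element to a point in general position, we see that it meets $\F$, necessarily in a Zariski-dense set. By compactness of $K$, we can choose finitely many points of this set, and $U$, so that for every $k'$ the set $k'^{-1}UP_\theta$ contains a fixed neighborhood of the image in $\F_\theta$ of one of them. Small neighborhoods of these points in $\overline X$ have positive measure, and if $\theta\neq\emptyset$ then $|\xi|$ is as large as we wish on them. Conformality gives (2).
\end{proof}

\subsection{Two reductions}

\begin{lem}\label{ss}
Let $\Gamma$ act properly and cocompactly on $G/H$. A finite-index subgroup of $\Gamma$ is isomorphic to a discrete subgroup of $G$ which acts properly and cocompactly on $G/H$ and whose Zariski closure is reductive and Zariski-connected.
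\end{lem}

\begin{proof}
We may assume that $G$ and $H$ are connected, and that $\Gamma$ is torsion-free with Zariski-connected closure $L$. Let $\varphi$ be the projection of $\Gamma$ to a Levi factor of $L$. It is the endpoint of a path of conjugates of the inclusion, so it preserves Jordan projections. Let $\Gamma_R$ be the intersection of $\Gamma$ with the radical of $L$. It is polycyclic, and $\Gamma/\Gamma_R$ is discrete in the semisimple quotient. Hence $\cd\varphi(\Gamma)<\infty$.

To see that $\varphi$ is injective we regard the volume as a characteristic class, as in \cite{Tho}. For a homomorphism $\psi:\Gamma\to G$, the invariant volume form of $G/H$ defines a cohomology class of degree $d=\dim G/H$ on the flat bundle $E\Gamma\times_\psi G/H$. For the inclusion, this bundle is homotopy equivalent to $\Gamma\backslash G/H$, and the class has a nonzero period. The period varies continuously along our path and is unchanged by conjugation, so it is nonzero for $\varphi$.

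The class for $\varphi$ is pulled back from the corresponding bundle over $B\varphi(\Gamma)$, whose fiber retracts onto $K_G/K_H$. Thus $\cd\varphi(\Gamma)\geq d-\dim K_G/K_H=\cd\Gamma$. The kernel of $\varphi$ is finitely generated, torsion-free and nilpotent, hence a Poincar\'e duality group. Therefore $\cd\Gamma=\cd\ker\varphi+\cd\varphi(\Gamma)$ (\cite{Bie}, Th.~5.5), and the kernel is trivial.

It follows that $\Gamma_R$ embeds in the center of the Levi factor. So it is central in $\Gamma$ and injects into the abelianization, and it is virtually a direct factor. By sharpness it is quasi-isometrically embedded in $G$, whence $\Vert\lambda(\gamma)\Vert\geq c|\gamma|$ on $\Gamma_R$. Therefore $\varphi(\Gamma_R)$ is discrete, and so is $\varphi(\Gamma)$. The limit cone of $\varphi(\Gamma)$ is generated by Jordan projections, so it lies in that of $\Gamma$. Thus $\varphi(\Gamma)$ acts properly on $G/H$, and it acts cocompactly because of its cohomological dimension.
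\end{proof}

By Lemma~\ref{ss} and (\ref{split}), Theorem~\ref{precise} implies Theorem~\ref{main}.

\begin{lem}\label{groupcase}
It suffices to prove Theorem~\ref{precise} for subgroups of $G\times G$ acting properly and cocompactly on $G$.
\end{lem}

\begin{proof}
By \cite{Bor}, $H$ has a uniform lattice $\Gamma_H$ which is the product of a lattice in the split center and of irreducible lattices in the noncompact simple factors of its identity component. We may assume that its Zariski closure is Zariski-connected. The group $\Gamma\times\Gamma_H$ acts properly and cocompactly on $G$, which has corank $\rk(G)$ under $G\times G$. Apply Theorem~\ref{precise} to it.

A hyperbolic group or an irreducible lattice is not a product of two infinite groups. So each $S_i$ and each $S'_i$ comes either from $\Gamma$ or from $\Gamma_H$. The factors and the center of $\Gamma_H$ contribute $\rk(H)$ to the sum in (4), which leaves $r$ for $\Gamma$.
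\end{proof}

\section{Counting in compact quotients of group manifolds}\label{counting}

From here to the end of Section~\ref{product}, $\Gamma$ is a discrete subgroup of $G\times G$ acting properly and cocompactly on $G$, and $r=\rk(G)\geq 1$. In this section $K,\aaa,\mu,W$ refer to $G$, and $m_\alpha$ is the multiplicity of the root $\alpha$.

\subsection{Proof of Theorem~\ref{count}}

For $\gamma\in\Gamma$ write $v_i=\mu(\gamma_i)$ and $\delta=v_1-v_2$. Note that
\begin{equation}\label{Phi}
\Phi(\gamma)=2\rho(\delta^+)+\sum_{\alpha>0}m_\alpha\min\big(\alpha(v_1),\alpha(v_2)\big).
\end{equation}

We begin with the upper bound. Let $\g_2$ be the sum of the root spaces $\g_\alpha$ with $\alpha>0$ and $\alpha(\delta)>0$. Let $\g_1$ be the sum of the other weight spaces of $\aaa$ in $\g$. Consider the elements $g=\exp(Y_1)\exp(Y_2)$, where $Y_i\in\g_i$ lies in a fixed small ball and its component on each positive root $\alpha$ has norm at most $e^{-\alpha(v_i)}$. By (\ref{Phi}) they form a set of volume at least $c\,e^{2\rho(\delta^+)-\Phi(\gamma)}$. They satisfy
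$$e^{v_1}ge^{-v_2}=\exp(\mathrm{Ad}(e^{v_1})Y_1)\,e^{\delta}\exp(\mathrm{Ad}(e^{v_2})Y_2),$$
where the two outer factors are bounded. Thus $\gamma$ sends a subset of a fixed compact set, with that volume, into $\{\mu=\delta^++O(1)\}$. By properness these images overlap with bounded multiplicity. The set $\{\mu=u+O(1)\}$ has volume $O(e^{2\rho(u)})$, and the upper bound follows for every $R$.

For the lower bound, let $F$ be a compact $K$-bi-invariant set with $\Gamma\cdot F=G$. Fix $u\in\aaa^+$. Then $K\times K$ is covered by the sets
$$K_\gamma=\{(k_1,k_2):\ k_1e^uk_2\gamma_2\in\gamma_1F\}.$$
For given $k_2$, the admissible $k_1$ have measure $O(e^{-2\rho(v_1)})$, and there are none unless $\mu(e^uk_2\gamma_2)=v_1+O(1)$.

For every $g\in G$ we have $\sigma(g,x)=\mu(g)+O(1)$ for all flags $x$ outside a set of Lebesgue measure $1/4$. So if $k_2$ is admissible, at least half of the flags $x$ satisfy
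$$\sigma(e^u,k_2\gamma_2x)=\sigma(e^uk_2\gamma_2,x)-\sigma(\gamma_2,x)=\delta+O(1).$$
By Fubini's theorem, the measure of the admissible $k_2$ is at most twice that of $B=\{x:\sigma(e^u,x)=\delta+O(1)\}$.

We use three classical facts (\cite{Hel}, Ch.~IV). The spherical function $\phi_\eta(e^u)=\int e^{(\eta-\rho)(\sigma(e^u,x))}dx$ is $W$-invariant in $\eta$. It satisfies $\phi_{\rho/2}(e^u)\leq Ce^{-\rho(u)/2}$. Finally, $\sigma(e^u,x)$ lies in the convex hull of $Wu$. Choosing $\eta\in W\rho/2$ with $\eta(\delta)=\rho(\delta^+)/2$, we find that $B$ has measure at most $Ce^{\rho(\delta)-\rho(\delta^+)/2-\rho(u)/2}$. If $B\neq\emptyset$, the third fact gives $\rho(u-\delta^+)\geq c\Vert u-\delta^+\Vert-C$. Altogether,
$$1\leq\sum_\gamma\mathrm{vol}(K_\gamma)\leq C\sum_\gamma e^{-\Phi(\gamma)}\,e^{-c\Vert u-\delta(\gamma)^+\Vert}.$$
By the upper bound, the terms with $\Vert u-\delta(\gamma)^+\Vert>R$ contribute less than $1/2$ when $R$ is large. \qed

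\subsection{Linearization}

We now assume that the Zariski closure $L$ of $\Gamma$ is reductive and Zariski-connected, and that $\Gamma$ is torsion-free. After conjugation, $K_L\subset K\times K$ and $\aaa_L\subset\aaa\times\aaa$. Let $\LL\subset\aaa_L^+$ be the limit cone of $\Gamma$ in $L$.

\begin{prop}\label{linear}
There are a surjective linear map $\pi:\aaa_L\to\R^r$, a linear form $J$ on $\aaa_L$, a sequence $T_n\to\infty$, and functions $\chi_n:\Gamma\to[0,1]$ supported in $\{\Vert\mu_L\Vert\leq CT_n\}$, such that
\begin{enumerate}
\item $W_L\LL\cap\ker\pi=\{0\}$;
\item the weights $\omega_n(\gamma)=T_n^{-r}\chi_n(\gamma)e^{-J(\mu_L(\gamma))}$ have total mass in $[c,C]$;
\item $T_n^{-r}\sum_\gamma|\chi_n(h\gamma h')-\chi_n(\gamma)|\,e^{-J(\mu_L(\gamma))}\to 0$ for all $h,h'\in\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
For $(w_1,w_2,w)\in W^3$ and $a=(a_1,a_2)\in\aaa_L$, put $v_i=w_ia_i$ and
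$$\pi(a)=w(v_1-v_2)\in\aaa\simeq\R^r,\qquad J(a)=J_1(v_1)+J_2(v_2),$$
where $J_1=\rho+\rho\circ w$ and $J_2=\rho-\rho\circ w$. Since $\Vert\pi(a)\Vert\geq\Vert a_1^+-a_2^+\Vert$, sharpness gives (1).

Let $\mathfrak c_T$ be the set of $a$ such that $v_1,v_2\in\aaa^+$, $\Vert\pi(a)\Vert\leq T$, and $\alpha(\pi(a))\geq T^{2/3}$ for all simple roots $\alpha$. If $\mu_L(\gamma)=a\in\mathfrak c_T$, then $\delta(\gamma)^+=\pi(a)$ and $\Phi(\gamma)=J(a)$. By Theorem~\ref{count}, for some triple $(w_1,w_2,w)$ and some sequence $T=T_n\to\infty$, the sum of $e^{-\Phi(\gamma)}$ over these $\gamma$ is at least $cT^r$. The upper bound of that theorem then forces $\pi$ to be surjective.

We claim that, for large $T$, we have $\Phi(\gamma)\leq J(a)$ whenever $a=\mu_L(\gamma)$ lies within $2\sqrt T$ of $\mathfrak c_T$. Indeed, $v_i^+-v_i=O(\sqrt T)$, so all simple roots are at least $T^{2/3}/2$ on $w(v_1^+-v_2^+)$. Hence $\Phi(\gamma)=J_1(v_1^+)+J_2(v_2^+)$.

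The vector $v_1^+-v_1$ is a nonnegative combination of simple coroots $\check\alpha$ with $\alpha(v_1^+)=O(\sqrt T)$. Such a root satisfies $\alpha(v_1^+-v_2^+)\leq O(\sqrt T)$, so $w\alpha<0$. Now $J_1$ is the sum, with multiplicities, of the set $\Psi=\{\beta>0:w\beta>0\}$. If $\beta\in\Psi$ and $\beta(\check\alpha)>0$, then $s_\alpha\beta\in\Psi$. So $J_1(\check\alpha)\leq 0$, and $J_1(v_1^+)\leq J_1(v_1)$. The argument for $J_2$ is symmetric, which proves the claim.

By the claim and Theorem~\ref{count}, the sum of $e^{-J(\mu_L(\gamma))}$ over this neighborhood of $\mathfrak c_T$ is $O(T^r)$. Set
$$\chi_n(\gamma)=\max\big(0,\,1-d(\mu_L(\gamma),\mathfrak c_{T_n})/\sqrt{T_n}\big).$$
Then (2) holds, and the support condition follows from (1). The differences in (3) are $O(T_n^{-1/2})$ and vanish outside the neighborhood.
\end{proof}

From now on $K,\aaa,\mu,W$ refer to $L$. For $g\in L$ and a compact set $\CC\subset L$, the set of \emph{returns} of $g$ to $\CC$ is
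$$R_\CC(g)=\{a\in\aaa:\ ge^a\in\Gamma\CC\}.$$
By Proposition~\ref{linear}(1),
\begin{equation}\label{graph}
\Vert\pi(a-a')\Vert\geq c\Vert a-a'\Vert-C\qquad\text{for all }a,a'\in R_\CC(g),
\end{equation}
with constants independent of $g$. Together with Lemma~\ref{shadow}(1) and the discreteness of $\Gamma$, this shows that
\begin{equation}\label{mult}
\text{the shadows $O(\gamma)$ with $\pi(\mu(\gamma))$ in a unit ball have bounded multiplicity,}
\end{equation}
uniformly in the ball.

\section{Conformal measures on the full flag variety}\label{conformal}

By Proposition~\ref{linear}, every weak limit of the measures $\sum_\gamma\omega_n(\gamma)\delta_{\gamma o}$ on $\overline X$ is nonzero and $J$-conformal. In this section we prove that no mass stays near the walls.

\begin{prop}\label{regular}
Every such limit $\nu$ is carried by $\F$. Equivalently, every $\beta\circ\mu$, for $\beta\in\Delta$, tends to infinity in $\omega_n$-measure.
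\end{prop}

Suppose that $\nu(X_\theta)>0$ for some $\theta\neq\emptyset$. Along a subsequence there are sets $\Sigma_n\subset\Gamma$, inside the support of $\omega_n$ and with $\omega_n(\Sigma_n)\geq c$, on which $\beta\circ\mu$ is bounded for $\beta\in\theta$ and tends uniformly to infinity for $\beta\notin\theta$. We first draw the following consequence.

\begin{lem}\label{boundedfibers}
There is a $\Gamma$-invariant Borel set $Y\subset X_\theta$ with $\nu(Y)>0$ such that $|\cdot|$ is bounded on each fiber of $y:Y\to\F_\theta$.
\end{lem}

\begin{proof}
Fix a large compact $K$-bi-invariant set $\CC$. For $\xi=k\ell\xi_\theta$ and an integer $s$, let $Z_s(\xi)\subset\R^r$ be the $1$-neighborhood of
$$\{\pi(a):\ a\in\aaa_\theta\cap R_\CC(k\ell),\ \beta(a)\geq s\text{ for all }\beta\notin\theta\}.$$
Let $\kappa_n$ be normalized Lebesgue measure on the ball of radius $CT_n$ in $\R^r$, with $C$ large. By Lemma~\ref{shadow}, for $\gamma\in\Sigma_n$ the projection of $\mu(\gamma)$ to $\aaa_\theta$ belongs to $R_\CC(k\ell)$ for a set of $\xi$ of measure at least $ce^{-J(\mu(\gamma))}$. Using (\ref{mult}), we get
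$$\liminf_n\int_{X_\theta}\kappa_n(Z_s(\xi))\,d\nu(\xi)\geq c,$$
with $c$ independent of $s$.

By Mazur's lemma and a diagonal argument, there are convex combinations $\kappa'_n$ of the $\kappa_i$, $i\geq n$, such that $\kappa'_n(Z_s(\xi))$ converges for all $s$ and almost all $\xi$. The limits decrease with $s$. So they are all at least some $\varepsilon>0$ on a set $Y_0$ of positive measure. Let $\kappa$ be an ultralimit of the $\kappa'_n$. It is a finitely additive, translation-invariant probability on the Borel sets of $\R^r$. Put $Y=\Gamma Y_0$.

If $\gamma k\ell\xi_\theta=k'\ell'\xi_\theta$, then $\gamma k\ell\in k'\ell'e^bN_\theta(K\cap L_\theta)$ for some $b\in\aaa_\theta$. Conjugation by $e^{-a}$ contracts $N_\theta$ as $s\to\infty$. Hence, for a fixed compact neighborhood $\CC'$ of $\CC$ and every $\xi=k\ell\xi_\theta\in Y$, the $1$-neighborhood $Z(\xi)$ of $\pi(\aaa_\theta\cap R_{\CC'}(k\ell))$ satisfies $\kappa(Z(\xi))\geq\varepsilon$.

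Suppose that $\xi_i=k\ell_i\xi_\theta\in Y$ with $|\xi_i|\to\infty$, and put $Z_i=Z(\xi_i)$. Let $b_{ij}\perp\aaa_\theta$ be the Cartan projection of $\ell_i^{-1}\ell_j$ in $L_\theta$, and $D_{ij}$ its norm. If $a,a'\in\aaa_\theta$ are returns of $k\ell_i,k\ell_j$ to $\CC'$, then $b_{ij}+a'-a$ is at bounded distance from $W\mu(\Gamma)$. Therefore
$$\Vert\pi(b_{ij})+\pi(a')-\pi(a)\Vert\geq cD_{ij}-C.$$
So every point of $(Z_i\cap Z_j)+\pi(b_{ij})$ lies at distance between $cD_{ij}-C$ and $CD_{ij}$ from $Z_i$. The $\kappa$-measure of the $D$-neighborhood of $Z_i$ is a bounded monotone function of $D$. It follows that $\kappa(Z_i\cap Z_j)\to 0$ as $j\to\infty$, for each $i$. We thus obtain arbitrarily many almost disjoint sets of measure at least $\varepsilon$, which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{regular}]
The measure $\nu|_Y$ is conformal. Let $\overline\nu$ be its image in $\F_\theta$, and use shadows for which Lemma~\ref{shadow}(2) applies to $\nu|_Y$. The analytic sets $B_D=y(Y\cap\{|\xi|>D\})$ decrease to the empty set. Given $\eta>0$, choose $D$ and a compact set $B$ disjoint from $B_D$ with $\overline\nu(\F_\theta\smallsetminus B)<\eta$.

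By Lemma~\ref{shadow}(2) and (\ref{mult}), the $\gamma\in\Sigma_n$ whose shadows miss $B$ have total weight at most $C\eta$, with $C$ independent of $\eta$. The other shadows lie in the $\varepsilon_n$-neighborhood $B^n$ of $B$, where $\varepsilon_n\to 0$. Each satisfies $\overline\nu(O(\gamma)\cap B_D)\geq c_De^{-J(\mu(\gamma))}$. So the corresponding elements have total weight at most $Cc_D^{-1}\overline\nu(B^n\smallsetminus B)$, which tends to $0$. For small $\eta$ this contradicts $\omega_n(\Sigma_n)\geq c$.
\end{proof}

Thus there is a $J$-conformal probability measure $\nu^+$ on $\F^+=L/P$. Using the points $\gamma^{-1}o$ with the same weights, we get a $(J\circ\iota)$-conformal probability measure $\nu^-$ on $\F$, which we identify with $\F^-=L/P^-$. We choose each $\nu^\pm$ to be an extreme point of the compact convex set of such measures. Then $\nu^+$ and $\nu^-$ are ergodic under $\Gamma$. Their supports are invariant, hence Zariski-dense.

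\section{Returns of Cartan orbits}\label{returns}

In this section we describe the returns of a typical element. Write $g^+=gP$ and $g^-=gP^-$. The map $g\mapsto(g^+,g^-,\sigma(g,1^+))$ identifies $L/M$ with the set of pairs of transverse flags times $\aaa$. The Bowen--Margulis--Sullivan measure is
$$dm(g)=e^{J(\sigma(g,1^+))+J(\iota\sigma(g,1^-))}\,d\nu^+(g^+)\,d\nu^-(g^-)\,da,$$
lifted to $L$ using Haar measure on $M$. It is a nonzero Radon measure, left $\Gamma$-invariant and right $MA$-invariant.

\subsection{The asymptotic subspace}

\begin{prop}\label{drift}
There is an $r$-dimensional subspace $E$ of $\aaa$, contained in $W\LL$ and spanned by $E\cap\aaa^+$, such that for $m$-almost every $g$:
\begin{enumerate}
\item for some compact $\CC$, we have $d(t,R_\CC(g))=o(\Vert t\Vert)$ as $t\to\infty$ in $E$;
\item for every compact $\CC$, we have $d(a,E)=o(\Vert a\Vert)$ as $a\to\infty$ in $R_\CC(g)$.
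\end{enumerate}
\end{prop}

We shall twice use the following observation. Let $\R^r$ act preserving a $\sigma$-finite measure. Suppose that almost every orbit visits, with positive upper density, some member of a countable family of sets of finite measure. Then there is an equivalent invariant probability measure. Indeed, by Wiener's ergodic theorem the ball averages of the indicator functions converge to integrable invariant functions, and a weighted sum of these is positive almost everywhere.

\begin{proof}
By Proposition~\ref{regular} there are sets $\Sigma_n$, inside the support of $\omega_n$ and with $\omega_n(\Sigma_n)\geq c$, on which all simple roots of $\mu$ tend to infinity. Apply Lemma~\ref{shadow} with $\theta=\emptyset$. The number of $\gamma\in\Sigma_n$ with $x\in O(\gamma)$ is $O(T_n^r)$ by (\ref{mult}), and its $\nu^+$-integral is at least $cT_n^r$. So there are sets $X_n\subset\F^+$ such that
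\begin{equation}\label{conical}
\nu^+(X_n)\geq c,\qquad\#\{\gamma\in\Sigma_n:\ x\in O(\gamma)\}\geq cT_n^r\quad\text{for }x\in X_n.
\end{equation}
Consider the following property of $g$: for some $\CC$, the $1$-neighborhood of $\pi(R_\CC(g)\cap\aaa^+)$ has positive upper density. It depends only on $g^+$, because $e^{-a}qe^a$ is bounded for fixed $q\in P$ and $a\in\aaa^+$. It is $\Gamma$-invariant, and by (\ref{mult}) it holds when $g^+\in\limsup X_n$. By ergodicity it holds almost everywhere.

The group $\exp(\ker\pi)$ acts properly and freely on $\Gamma\backslash L$. The quotient $\Omega$ carries an action of $\R^r$ preserving the measure induced by $m$. By the observation above, this measure is equivalent to an invariant probability measure.

Fix $\CC$ and consider the invariant set of $g$ with $R_\CC(g)\neq\emptyset$. In linear coordinates on $\aaa$, define $f_g:\R^r\to\aaa$ by
$$f_g^i(x)=\inf\{a^i+C_1\Vert x-\pi(a)\Vert:\ a\in R_\CC(g)\}.$$
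For $C_1$ large, (\ref{graph}) shows that $f_g$ is finite and Lipschitz, and that $f_g(\pi(a))=a+O(1)$ on $R_\CC(g)$. Let $d_g(x)=d(x,\pi(R_\CC(g)))$. Both $f_g(x)-f_g(0)$ and $d_g(x)-d_g(0)$ are cocycles over $\Omega$, uniformly Lipschitz in $x$.

By Birkhoff's theorem in rational directions, such a cocycle is almost surely a linear function of $x$ up to $o(\Vert x\Vert)$. For $d_g\geq 0$ this linear function vanishes. For $f_g$ it is then a section of $\pi$, whose image $E(g)$ satisfies (1) and lies in $W\LL$. Property (2) follows from (1) and (\ref{graph}), by comparing $a$ with a return close to the point $t\in E(g)$ such that $\pi(t)=\pi(a)$.

For large $\CC$, the asymptotic directions of $R_\CC(g)\cap\aaa^+$ lie in $E(g)\cap\aaa^+$, and they span $E(g)$ by the density property. So $E(g)$ is a $\Gamma$-invariant function of $g^+$. By ergodicity it is constant.
\end{proof}

We fix $v_+\in E\cap\aaa^+$ such that $\beta(v_+)>0$ for every $\beta\in\Delta$ with $\beta|_E\neq 0$.

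\subsection{Returns in a prescribed affine subspace}

Call a compact set $\KK\subset L$ \emph{good} if Proposition~\ref{drift}(1) holds uniformly for $g\in\KK$, with a single $\CC$. Then (2) also holds uniformly on $\KK$, for each $\CC$. By Egorov's theorem, good sets exhaust $m$.

Let $\bb$ be any complement of $E$ in $\aaa$. If $g$ has a return $a$ to a good set $\KK$, then (2) shows that
\begin{equation}\label{unique}
\text{every return of $g$ to $\CC$ in $a+\bb$ is at bounded distance from $a$,}
\end{equation}
with a bound depending only on $\KK$, $\CC$, and $\bb$. By (2) again, almost every orbit of $\exp\bb$ in $\Gamma\backslash L$ is free and proper. After discarding a null set, the quotient $\Omega_\bb=\Gamma\backslash L/\exp\bb$ is therefore a standard measure space with a measure-preserving action of $E$.

\begin{lem}\label{tight}
The measure on $\Omega_\bb$ is equivalent to an $E$-invariant probability measure $\mathbb P_\bb$. Consequently, for any finite measure $m'\ll m$ and any $\varepsilon>0$, there is a good set $\KK$ such that
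$$m'\{g:\ R_\KK(g)\cap(t+\bb)=\emptyset\}<\varepsilon\qquad\text{for all }t\in E.$$
One may take $\KK$ inside a member of any given increasing sequence of Borel sets exhausting $m$.
\end{lem}

\begin{proof}
By the ergodic theorem on $\Omega$, almost every $g$ has at least $cT^r$ returns to some good set which are $1$-separated and of norm at most $T$, for all large $T$. By uniformity in (2), only boundedly many of them project along $\bb$ into a given unit ball of $E$. So the observation above applies to $\Omega_\bb$.

The image of $m'$ is absolutely continuous with respect to $\mathbb P_\bb$, and the image of a large good set has $\mathbb P_\bb$-measure close to $1$. The remaining assertions follow from the invariance of $\mathbb P_\bb$.
\end{proof}

\section{Recurrence along the walls}\label{walls}

In this section we determine the structure of $\nu^\pm$. For a product $S$ of simple factors of $\overline L$, we use the notation $\Delta_S,\aaa_S,N_S,\F_S^\pm$, and we write $p_S$ for the projections to $S$ and to $\aaa_S$. We call $S\neq 1$ a \emph{block} if each $\nu^\pm$ is the product of a measure $\nu_S^\pm$ on $\F_S^\pm$ with a measure on the flag variety of the remaining factors. The complement of a block in a larger block is a block, so $\overline L$ is a product of minimal blocks.

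\begin{prop}\label{dichotomy}
A minimal block $S$ is of one of the following types.
\begin{enumerate}
\item[(a)] $S$ is simple, the $\nu_S^\pm$ are Lebesgue measures, and $\aaa_S\subset E$.
\item[(b)] $p_S(E)$ is a line and $p_S(\Gamma)$ is discrete. Moreover, let $\alpha\in\Delta_S$ be nonzero on $E$ and let $\bb\subset\ker\alpha$ be a complement of $E$. Then, for the returns $a\in t+\bb$ given by Lemma~\ref{tight}, $p_S(a)$ is bounded in probability, uniformly in $t\in E\cap\ker p_S$.
\end{enumerate}
\end{prop}

The proof will be given in Subsection~\ref{proofdichotomy}. We often pass from $g$ to $gu$, with $u\in N_S$ random. This always means that the $S$-component of $(gu)^-$ is chosen, given $g$, with a law absolutely continuous with respect to $\nu_S^-$. Since $S$ is a block, if the law of $g$ is absolutely continuous with respect to $m$, then so is that of $gu$.

\subsection{The Hopf argument}

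Let $S$ be a block. Say that $\theta\subset\Delta_S$ is \emph{recurrent} if there are a complement $\bb$ of $E$, vectors $t_n\in E$, a compact set $\CC$, and sets $U_n\subset\CC$ with $\inf m(U_n)>0$, with the following property. Each $g\in U_n$ has a return $a_n(g)\in t_n+\bb$ to $\CC$ such that, uniformly in $g$,
$$\beta(a_n(g))=O(1)\ \text{ for }\beta\in\theta,\qquad\beta(a_n(g))\to+\infty\ \text{ for }\beta\in\Delta_S\smallsetminus\theta.$$

This notion is reversible. Translation by $t_n$ preserves $\mathbb P_\bb$. So the endpoints $ge^{a_n(g)}$, moved into $\CC$ by $\Gamma$ and thickened by the unit ball of $\bb$, also form sets of measure bounded below. Their elements have returns $-a_n+O(1)$ in $-t_n+\bb$.

The empty set is recurrent for every block. Indeed, take $\bb=\ker\pi$ and $\CC$ large. By (\ref{conical}) and (\ref{mult}), the $g\in\CC$ with $g^+\in X_n$ have suitable returns in $t+\bb$ for a definite proportion of the $t\in E$ of norm $O(T_n)$. Fubini's theorem provides $t_n$.

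In Lemmas \ref{hopf} and \ref{holonomy}, parabolic subgroups are taken in $S$. Let $Q$ be the product of the noncompact simple factors of the adjoint group of the Levi factor of $P_\theta$. Both $P_\theta$ and $P_\theta^-$ map to $Q$.

\begin{lem}\label{hopf}
Let $\theta\subset\Delta_S$ be recurrent and let $Z$ be a compact metric $Q$-space. Let $F:S\to Z$ be a Borel map, defined for $g^-$ in an invariant set of full measure, such that $F(\gamma gq)=q^{-1}F(g)$ for $\gamma\in\Gamma$ and $q\in P_\theta^-$. Then, for $\nu_S^+$-almost every $g^+$, the map $u\mapsto uF(gu)$ on $N_S$ is constant almost everywhere with respect to $\nu_S^-$. The same holds with the signs exchanged.
\end{lem}

\begin{proof}
View $F$ as a map on $L$. Choose $g$ according to $m|_\CC$, and then $u\in N_S$ in the full measure class given by $\nu_S^-$. By Lusin's theorem, $F$ is continuous above compact subsets of $S/P_\theta^-$ of nearly full measure. Let $\varepsilon>0$. By Lemma~\ref{tight} there is a good set $\KK$, lying above such a compact set, with the following property. For each $n$, outside a set of pairs $(g,u)$ of measure $\varepsilon$, the element $u$ lies in a fixed compact set and both $g$ and $gu$ have returns to $\KK$ in $t_n+\bb$.

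Take such a pair with $g\in U_n$, and put $a=a_n(g)$. We have $e^{-a}ue^a=u_1u_2$, where $u_1$ is a bounded element of the Levi factor and $u_2\in N_\theta$ tends to $1$. So $a$ is a return of both $g$ and $gu$ to a fixed compact set. By (\ref{unique}), it is at bounded distance from their returns to $\KK$.

Write $ge^a=\gamma h$ with $h\in\CC$. It follows that $h$ and $hu_1u_2$, and hence also $hu_1$, lie above a fixed finite union of $\Gamma$-translates of the Lusin set. Therefore the distance from $F(hu_1u_2)$ to $F(hu_1)=u_1^{-1}F(h)$ tends to $0$. The image of $e^a$ in $Q$ is bounded. We conclude that $uF(gu)=F(g)$ for every pair that satisfies our conditions for infinitely many $n$.

Let $f(g)$ be the conditional probability that $uF(gu)\neq F(g)$. Since $\varepsilon$ is arbitrary, $\int_{U_n}f\,dm\to 0$. So $f$ vanishes on a set of positive measure. The conclusion thus holds for a set of $g^+$ of positive measure. This set is $\Gamma$-invariant, hence of full measure. The last assertion follows by reversibility.
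\end{proof}

\begin{lem}\label{metric}
Let $\Gamma$ act isometrically on a separable metric space. Any measurable $\Gamma$-equivariant map $f$ from $L/MA$ to this space is constant $m$-almost everywhere.
\end{lem}

\begin{proof}
Repeat the preceding proof with $S=\overline L$ and $\theta=\emptyset$, using Lusin sets in $L/MA$. The distance from $f(g)$ to $f(gu)$ equals that from $f(h)$ to $f(hu_2)$, which tends to $0$. So $f$ depends only on $g^+$, and by reversibility only on $g^-$. Any two flags have a set of common transverse flags of positive measure, so $f$ is constant.
\end{proof}

\subsection{Holonomy}

Call $\alpha\in\Delta$ \emph{round} if the conditional measures of $\nu^+$ and $\nu^-$ on the fibers of $\F^+\to L/P_{\{\alpha\}}$ and $\F^-\to L/P^-_{\{\alpha\}}$ are rotation-invariant. Equivalently, their lifts to $K$ are right invariant under $K\cap L_{\{\alpha\}}$. If all simple roots of a simple factor are round, then this factor is a block carrying Lebesgue measures.

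If $\alpha$ is round, right multiplication by the root groups of $\alpha$ and $-\alpha$ preserves the measure class of $m$. So does a representative of the reflection $s_\alpha$. By Proposition~\ref{drift} this gives $s_\alpha E=E$. Therefore
\begin{equation}\label{coroot}
\text{if $\alpha$ is round and $\alpha|_E\neq 0$, then }\check\alpha\in E.
\end{equation}

\begin{lem}\label{holonomy}
Let $\theta\subset\Delta_S$ be recurrent. Let $S'$ be the product of the simple factors of $S$ all of whose simple roots lie in $\theta$. Then $S'$ is trivial or a block, and every root in $\theta\smallsetminus\Delta_{S'}$ is round.
\end{lem}

\begin{proof}
We treat $\nu^-$, the case of $\nu^+$ being symmetric. For the $\star$-action of $S$, the group $\Gamma$ fixes $\nu_S^-$ up to scalars. Disintegrate $\nu_S^-$ over $S/P_\theta^-$ into measures $\nu_y$. Let $Z$ be the space of nonzero measures on $P_\theta^-/P^-$ up to scale. The $\star$-action of $P_\theta^-$ on $Z$ factors through $Q$, and Lemma~\ref{hopf} applies to
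$$F(g)=[\,g^{-1}\star\nu_{gP_\theta^-}\,].$$

By that lemma, for almost every $x\in\F_S^+$, the map $F$ agrees almost everywhere with a continuous map on the open set where $g^-$ is transverse to $x$. These open sets cover $S$, by Zariski density. So $F$ has a continuous $\Gamma$-invariant version on
$$\mathcal S=\{g\in S:\ g^+\in\operatorname{supp}\nu_S^+,\ g^-\in\operatorname{supp}\nu_S^-\}.$$
By continuity, this version satisfies
\begin{equation}\label{moves}
F(gb)=b^{-1}F(g)\qquad\text{whenever }g,gb\in\mathcal S\text{ and }b\in P\cup P^-.
\end{equation}
Any two points of $\mathcal S$ are joined by finitely many such moves, again by Zariski density.

After a left translation and a conjugation of $\Gamma$, we may assume that $p_S(\Gamma)$ contains a loxodromic element $\gamma_0\in MA$ with attracting flag $P$. Then $1\in\mathcal S$. Let $Q_0\subset Q$ be the stabilizer of $F(1)$, which is closed. Let $q:N_\theta^-P_\theta\to Q$ be the Levi component. If $\gamma=\overline ub\in p_S(\Gamma)$ with $\overline u\in N^-$ and $b\in P$, then $\overline u\in\mathcal S$, and (\ref{moves}) gives $F(1)=F(\gamma)=q(\gamma)^{-1}F(1)$. So $q(\gamma)\in Q_0$, and $Q_0$ is Zariski-dense. Its Lie algebra is therefore that of a product $Q_1$ of simple factors of $Q$.

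Take two such elements $\gamma_i=\overline u_i\ell_iu_i$, for $i=1,2$, now decomposed with $\overline u_i\in N_\theta^-$, $\ell_i$ in the Levi factor, and $u_i\in N_\theta$. For large $n$ we have $\gamma_1\gamma_0^n\gamma_2\in N^-P$ and
$$q(\gamma_1\gamma_0^n\gamma_2)=q(\gamma_1)\,q(u_1\gamma_0^n\overline u_2\gamma_0^{-n})\,q(\gamma_0)^n\,q(\gamma_2).$$
Hence $q(u_1\gamma_0^n\overline u_2\gamma_0^{-n})$ lies in $Q_0$. It tends to $1$, so it lies in $Q_1$ for large $n$. This is an algebraic condition on $\gamma_0^n$, and the Zariski closure of the large powers of $\gamma_0$ contains $1$. So $q(u_1\overline u_2)\in Q_1$ whenever it is defined. By Zariski density this holds for all $u_1\in N_\theta$ and $\overline u_2\in N_\theta^-$.

For $\beta\in\Delta_S\smallsetminus\theta$, a computation in $\mathrm{SL}_2$ now shows that $\exp(\R\check\beta)$ maps into $Q_1$. So $Q_1$ contains every simple factor of $Q$ whose diagram is adjacent to such a root $\beta$. These are all the factors of $Q$ outside $S'$.

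By (\ref{moves}) and normality, the identity components of these factors fix every $F(g)$. Their maximal compact subgroups are transitive on their flag varieties. So $F(g)$ is the product of the rotation-invariant measure with a class of measures $F'(g)$ on $\F_{S'}^-$. This proves roundness. Finally, (\ref{moves}) shows that $p_{S'}(g)\star F'(g)$ is constant on $\mathcal S$. So the $\F_{S'}^-$-factor of $\nu_y$ does not depend on $y$, and $\nu^-$ splits along $S'$.
\end{proof}

\subsection{Reaching a wall}

We now produce recurrent sets. Fix a block $S$ and a finite measure $m'\ll m$. Let $\theta_0$ be the set of roots in $\Delta_S$ that vanish on $E$. The first lemma shows that these roots cause no trouble.

\begin{lem}\label{zero}
Let $\bb$ be a complement of $E$, let $\KK$ be a good set, and let $\varepsilon,R>0$. There is $R'$ such that for every $t\in E$, all $g$ outside a set of $m'$-measure $\varepsilon$ have the following property. If $a\in t+\bb$ is a return of $g$ to $\KK$ and $\beta(a)\geq-R$ for all $\beta\in\Delta_S\smallsetminus\theta_0$, then $\beta(a)\geq-R'$ for all $\beta\in\Delta_S$.
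\end{lem}

\begin{proof}
Choose $u\in N_S$ at random with a nonzero component on every simple root of $S$. This is possible because $\nu_S^-$ has Zariski-dense support. By Lemma~\ref{tight}, outside a set of measure $\varepsilon$, there is such a $u$ in a fixed compact set of such elements for which $gu$ has a return $a'\in t+\bb$ to a fixed good set. We show that
$$D=\max\Big(\Vert a'-a\Vert,\ \max_{\beta\in\Delta_S}\big(-\beta(a)\big)\Big)$$
is then bounded. Suppose that $D\to\infty$ along a sequence of such configurations.

Write $e^{-a}ue^a=u_2u_1$ with $u_2\in N_{\theta_0}$ and $u_1\in N\cap L_{\theta_0}$. Both have Cartan projection $O(D)$. For $t_1=C_1Dv_+$ with $C_1$ large, $e^{-t_1}u_2e^{t_1}$ is bounded. Let $t_2\in E$ have norm $O(D)$. By goodness, $ge^{a+t_1}$ and $gue^{a'+t_1+t_2}$ are both within $o(D)$ of $\Gamma$. Since $L_{\theta_0}$ centralizes $E$, it follows that
$$\mu(u_1e^{a'-a+t_2})\in\mu(\Gamma)+o(D).$$
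Let $b$ be the Cartan projection of $u_1e^{a'-a}$ in $L_{\theta_0}$. The left-hand side is then $(b+t_2)^+$. Choose $t_2$ so that $\pi(b+t_2)=0$. Proposition~\ref{linear}(1) gives $b+t_2=o(D)$.

The Iwasawa components of $u_1e^{a'-a+t_2}$ therefore satisfy $a'-a+t_2=o(D)$ and $\mu(u_1)=o(D)$. As $a'-a\in\bb$ and $t_2\in E$, we get $a'-a=o(D)$. For $\beta\in\theta_0$, the $\beta$-component of $u_1$ has norm at least $ce^{-\beta(a)}$, so $-\beta(a)\leq o(D)$. Thus $D=o(D)$, a contradiction.
\end{proof}

If $p_S(E)$ were zero, Lemma~\ref{zero} and (\ref{unique}) would contradict the existence of the returns $-a_n$ obtained by reversing the recurrence of the empty set. Hence
\begin{equation}\label{nonzero}
p_S(E)\neq 0\quad\text{for every block }S.
\end{equation}

Let $v\in E$ satisfy $p_S(v)\in\aaa_S^+$, and suppose that
$$I=\{\alpha\in\Delta_S\smallsetminus\theta_0:\ \alpha(v)=0\}$$
is nonempty. Let $t_n=nv$; if $v=0$, allow instead any sequence $t_n\in E\cap\ker p_S$. Fix a complement $\bb$ of $E$. For $\alpha\in I$, the space $\bb_\alpha=(\bb\oplus\R v_+)\cap\ker\alpha$ is also a complement of $E$.

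\begin{lem}\label{wall}
For every $\varepsilon>0$ there are a good set $\KK$ and a number $R'$ such that, for large $n$, all $g$ outside a set of $m'$-measure $\varepsilon$ have returns $a_\alpha\in t_n+\bb_\alpha$ to $\KK$ for all $\alpha\in I$, one of which satisfies $\beta(a_\alpha)\geq-R'$ for all $\beta\in\Delta_S$. Consequently there is a recurrent set $\theta\subset\Delta_S$ which meets $I$ and whose roots all vanish on $v$.
\end{lem}

\begin{proof}
The returns exist by Lemma~\ref{tight}, and we may assume that $g$ itself lies in a good set. If $\beta\in\Delta_S$ and $\beta(v)>0$, then $\beta(a_\alpha)\to+\infty$, because $a_\alpha=nv+o(n)$.

Write $a_\alpha=t_n+s_\alpha v_++b_\alpha$ with $b_\alpha\in\bb$. Proposition~\ref{drift}(2), applied at $ge^{a_\beta}$, gives
\begin{equation}\label{compare}
a_\alpha-a_\beta=(s_\alpha-s_\beta)v_++o(|s_\alpha-s_\beta|)+O(1)\qquad(\alpha,\beta\in I).
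\end{equation}
Choose $\alpha$ with $s_\alpha$ maximal. For $\beta\in I$ we have $\beta(a_\beta)=0$ and $\beta(v_+)>0$, so $\beta(a_\alpha)$ is bounded below. Lemma~\ref{zero} takes care of the roots in $\theta_0$.

Now pass to a subsequence, and to sets of measure bounded below on which $\alpha$ is fixed. We may assume that the laws of $(\beta(a_\alpha))_\beta$ converge on the compact space $[-R',+\infty]^{\Delta_S}$. Choose $\theta$ such that the points whose finite coordinates are exactly those in $\theta$ have positive limit mass. Then $\theta$ is recurrent and contains $\alpha$.
\end{proof}

Note that this last extraction can be performed inside any given sequence of sets of measure bounded below.

\subsection{Proof of Proposition~\ref{dichotomy}}\label{proofdichotomy}

Since $S$ is minimal, Lemma~\ref{holonomy} shows that every recurrent set $\theta\neq\Delta_S$ consists of round roots. Let $\Theta$ be the set of round roots in $\Delta_S\smallsetminus\theta_0$. By (\ref{coroot}), their coroots lie in $E$.

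Assume first that $\Theta\neq\emptyset$. Suppose that some root outside $\Theta$ is adjacent to $\Theta$. Let $w\in E$ be the combination of the coroots of $\Theta$ on which all roots of $\Theta$ equal $1$; its coefficients are positive. The roots outside $\Theta$ that are adjacent to it are negative on $w$, hence nonzero on $E$ and positive on $v_+$. The remaining roots outside $\Theta$ vanish on $w$. Let $v=v_++sw$, where $s>0$ is the first time at which an adjacent root vanishes. Lemma~\ref{wall} gives a recurrent set which is disjoint from $\Theta$ and meets $\Delta_S\smallsetminus\theta_0$. Its roots are round, contrary to the definition of $\Theta$.

So $\Theta$ contains all the simple roots of some simple factor. That factor is a block, hence equals $S$, and we are in case (a).

Assume now that $\Theta=\emptyset$. Then the only possible recurrent set meeting $\Delta_S\smallsetminus\theta_0$ is $\Delta_S$. The cone $p_S(E)\cap\aaa_S^+$ is pointed and spans $p_S(E)$. If its dimension were at least $2$, we could take $v\in E$ with $p_S(v)\neq 0$ on its relative boundary, and Lemma~\ref{wall} would give a contradiction. By (\ref{nonzero}), $p_S(E)$ is a line.

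If $p_S(\Gamma)$ were not discrete, its closure would contain the identity component of a simple factor, by Zariski density. This group would fix $\nu_S^\pm$ up to scale, so its maximal compact subgroup would preserve them. The factor would be a block with round roots, hence equal to $S$. By (\ref{nonzero}) this contradicts $\Theta=\emptyset$.

Finally, let $\alpha$ and $\bb$ be as in (b). Suppose that there are $t_n\in E\cap\ker p_S$, and sets of measure bounded below, on which the returns $a_\alpha\in t_n+\bb$ satisfy $p_S(a_\alpha)\to\infty$. Apply Lemma~\ref{wall} with $v=0$ inside these sets, noting that $\bb_\alpha=\bb$. The recurrent set obtained must be $\Delta_S$. So for some $\beta\in I$, the vector $p_S(a_\beta)$ is bounded on subsets of measure bounded below. There $\alpha(a_\beta-a_\alpha)$ is bounded, so $a_\beta-a_\alpha$ is bounded by (\ref{compare}). This contradiction proves (b). \qed

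\section{Product decomposition of $\Gamma$}\label{product}

In this section we prove Theorem~\ref{precise} for group manifolds, which suffices by Lemma~\ref{groupcase}. Let $S_0$ be the product of the minimal blocks of type (a), and let $S_1,\dots,S_s$ be the others. We abbreviate $\aaa_{S_i}$ and $p_{S_i}$ to $\aaa_i$ and $p_i$, and we set $\Gamma_i=\overline\Gamma\cap S_i$.

\subsection{A dimension count}

Let $i\geq 1$. Choose $g$ and $u\in N_{S_i}$, with all simple root components of $u$ nonzero, such that Proposition~\ref{drift} holds for both $g$ and $gu$. The elements $ge^{-nv_+}$ and $gue^{-nv_+}$ are within $o(n)$ of $\Gamma$. Their relative position $e^{nv_+}ue^{-nv_+}$ has Cartan projection in $\aaa_i$, of norm at least $cn$ for large $n$. So $\LL\cap\aaa_i$ contains a nonzero vector $v_i$. Replacing it by $v_i+\iota v_i$, we may assume that $-v_i\in Wv_i$.

The set $\z_0=\LL\cap\z$ is a linear subspace, and it contains $E\cap\z$. Also $\aaa_0^+\subset\LL$, because $\aaa_0\subset E$. By convexity of $\LL$, the subspace
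$$V=\z_0\oplus\aaa_0\oplus\R v_1\oplus\dots\oplus\R v_s$$
lies in $W\LL$. So $\pi$ is injective on $V$, and
$$r=\dim(E\cap\z)+\dim p(E)\leq\dim V\leq r.$$
Equality holds throughout. Therefore
\begin{equation}\label{dimension}
E\cap\z=\z_0,\qquad p(E)=\aaa_0\oplus\bigoplus_{i\geq 1}p_i(E),\qquad r=\dim\z_0+\dim\aaa_0+s.
\end{equation}

\subsection{Splitting}

\begin{prop}\label{splitting}
The group $\Gamma_0$ is a lattice in $S_0$, the product $\Gamma_0\times\dots\times\Gamma_s$ has finite index in $\overline\Gamma$, and $\mu(\Gamma\cap\ker p)$ is a lattice in $\z_0$.
\end{prop}

\begin{proof}
For $i\geq 1$ choose a simple root $\alpha_i$ of $S_i$ which is nonzero on $E$. Choose a complement $\z_1$ of $\z_0$ in $\z$. By (\ref{dimension}),
$$\bb=\z_1\oplus\bigoplus_{i\geq 1}(\aaa_i\cap\ker\alpha_i)$$
is a complement of $E$. A measurable section $\tau:\Omega_\bb\to L$ defines cocycles $a(t,x)\in t+\bb$ and $\gamma(t,x)\in\Gamma$ by
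$$\tau(x)\,e^{a(t,x)}=\gamma(t,x)\,\tau(t\cdot x)\qquad(t\in E,\ x\in\Omega_\bb).$$
The law of $\tau(t\cdot x)$ under $\mathbb P_\bb$ does not depend on $t$. Hence, for $0\leq i\leq s$,
\begin{equation}\label{bounded}
p_i(\gamma(t,\cdot))\text{ is bounded in probability, uniformly in }t\in E\cap\ker p_i.
\end{equation}
For $i=0$ this holds because $p_0(\bb)=0$. For $i\geq 1$ it follows from Proposition~\ref{dichotomy}(b).

Take $t\in\aaa_0$. The groups $p_i(\Gamma)$, for $i\geq 1$, are discrete. So with high probability $p(\gamma(t,x))$ lies in a fixed finite union of cosets of $\Gamma_0$. The law of $p_0(\tau(x))$ is absolutely continuous with respect to Haar measure, since $S_0$ carries Lebesgue measures. It follows that some compact set $B\subset\Gamma_0\backslash S_0$ satisfies $\mathrm{vol}(B\cap Be^{t})\geq c$ for all $t\in\aaa_0$. By the mean ergodic theorem, $L^2(\Gamma_0\backslash S_0)$ contains a nonzero vector fixed by $\exp\aaa_0$. By Mautner's lemma this vector is fixed by all root groups, hence by the identity component of $S_0$. So $\Gamma_0$ is a lattice. The group $p_0(\Gamma)$ normalizes it and is therefore discrete too.

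Let $D=\overline\Gamma/(\Gamma_0\times\dots\times\Gamma_s)$. For $t\in E$ with $p(t)\in\aaa_i$, the image of $\gamma(t,\cdot)$ in $\overline\Gamma/\Gamma_i$ is uniformly bounded in probability, by (\ref{bounded}). These subspaces span $E$, by (\ref{dimension}). By the cocycle identity, the image of $\gamma(t,\cdot)$ in $D$ is bounded in probability uniformly in $t\in E$.

Consider the unitary representation of $E$ on $L^2(\Omega_\bb,\ell^2(D))$ defined by this cocycle. The indicator function of a large finite subset of $D$ has a matrix coefficient bounded below. So there is a nonzero, nonnegative invariant vector. It defines a $\Gamma$-equivariant, right $A$-invariant map $L\to\ell^2(D)$. Normalize it where it is nonzero, and average it over $M$. By Lemma~\ref{metric} the result is constant. Thus $\ell^2(D)$ has a nonzero invariant vector, and $D$ is finite.

Finally, $\mu(\Gamma\cap\ker p)$ is a discrete subgroup of $\z_0$. For $t\in\z_0$, with high probability $p(\gamma(t,x))$ lies in a fixed finite set by (\ref{bounded}), and $\mu(\gamma(t,x))=t+o(\Vert t\Vert)$ by Proposition~\ref{drift}(2). So this subgroup spans $\z_0$.
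\end{proof}

\subsection{Proof of Theorem~\ref{precise}}

By Proposition~\ref{splitting}, every element of $\overline\Gamma$ has a lift $\gamma\in\Gamma$ such that the $\z$-component of $\mu(\gamma)$ is at bounded distance from $\z_1$. Since $\LL\cap\z_1=0$, these lifts satisfy
\begin{equation}\label{lift}
\Vert\mu(\gamma)\Vert\leq C\Vert p(\mu(\gamma))\Vert+C.
\end{equation}
As $\Gamma$ is quasi-isometrically embedded in $L$, so is $\overline\Gamma$ in $\overline L$, and so is each of its virtual direct factors.

Let $i\geq 1$. We show that $\Gamma_i$ is Anosov by a connectedness argument in the spirit of \cite{Ka1}. Let $\LL'=\LL\cap(\aaa_i\oplus\z)$. Let $V'$ be the sum of the summands of $V$ other than $\R v_i$. Then $W\LL'+V'\subset W\LL$. So the hyperplane $\ker\pi\oplus V'$ meets $W\LL'$ only inside $V'$, hence only inside $\z$.

The set $W(\LL'\smallsetminus\z)$ avoids this hyperplane and contains $\pm v_i$, so it is disconnected. The convex set $\LL'\smallsetminus\z$ therefore misses the kernel of some simple root $\alpha$ of $S_i$. By (\ref{lift}), the limit cone of $\Gamma_i$ lies in $p(\LL')$. Hence $\alpha(\mu(\gamma))\geq c|\gamma|-C$ on $\Gamma_i$, and $\Gamma_i$ is word hyperbolic and Anosov. It is Zariski-dense in $S_i$, so it is nonelementary.

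The lattice $\Gamma_0$ is virtually a product of irreducible lattices. Those of rank one are quasi-isometrically embedded, hence Anosov, and we add them to the list of the $\Gamma_i$. Let $\Lambda\subset S'$ be one of higher rank. It remains to see that $\Lambda$ is uniform.

Finite-index subgroups of $\Lambda$ have finite abelianization \cite{Mar}. By (\ref{split}), $\Gamma$ is therefore virtually a product $\widetilde\Lambda\times\Gamma'$, where $\Gamma'$ projects trivially to $S'$, and $\widetilde\Lambda$ is a lattice in the group $\widetilde S$ of elements of $p^{-1}(S')$ whose Cartan projection has zero $\z$-component. The group $\widetilde S\,\Gamma'$ is closed, and its Cartan projection is $\aaa_{S'}^++\mu(\Gamma')$. So its limit cone lies in $\LL$, and its finite-index intersection with $G\times G$ acts properly on $G$. The subgroup $\widetilde\Lambda\times\Gamma'$ acts cocompactly on $G$, so it is cocompact in $\widetilde S\,\Gamma'$. Thus $\Lambda$ is uniform.

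The rank formula is (\ref{dimension}). This proves Theorem~\ref{precise}, and with it Theorem~\ref{main}. \qed

\section{Application to standard quotients}\label{application}

In this section we return to a general $G/H$ and prove Theorem~\ref{standard} and Corollary~\ref{dense}.

\subsection{The indecomposable case}

Assume that $r\geq 2$ and that $\Gamma$ is not virtually a product of two infinite groups. By Theorem~\ref{main}, $\Gamma$ is virtually an irreducible uniform lattice of rank $r$. Such a lattice is arithmetic, and its image under any real linear representation has semisimple Zariski closure (\cite{Mar}, Ch.~IX). So Theorem~\ref{precise} applies to a finite-index subgroup of $\Gamma$ itself. It shows that $\Gamma$ is a uniform lattice in its Zariski closure, which has real rank $r$. This closure acts properly on $G/H$ because $\Gamma$ does. This proves Theorem~\ref{standard} in case (1).

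\subsection{The case of simple groups}

Case (2) reduces to case (1) by the following lemma.

\begin{lem}
If $\g$ is simple and $r\geq 2$, then a discrete subgroup $\Gamma$ of $G$ acting properly and cocompactly on $G/H$ is not virtually a product of two infinite groups.
\end{lem}

We need two consequences of Onishchik's classification \cite{Oni} of the decompositions $\mathfrak s=\mathfrak s_1+\mathfrak s_2$ of a complex simple Lie algebra as a sum of two proper reductive subalgebras.
\begin{itemize}
\item[(i)] If $\mathfrak s_1$ is not simple, then $(\mathfrak s,\mathfrak s_2)$ is isomorphic to $(\mathfrak{sl}_{2n},\mathfrak{sp}_{2n})$, $(\mathfrak{so}_7,\g_2)$, or $(\mathfrak{so}_{2n+2},\mathfrak{so}_{2n+1})$. In the first case $\mathfrak s_1=\mathfrak{gl}_{2n-1}$.
\item[(ii)] If $\mathfrak s_1\simeq\mathfrak s_2$, then $\mathfrak s=\mathfrak{so}_8$ and $\mathfrak s_1\simeq\mathfrak{so}_7$.
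\end{itemize}
The last two pairs in (i) have corank $1$, and their real forms have corank at most $1$.

\begin{proof}
By Lemma~\ref{ss} we may assume that the Zariski closure $L$ of $\Gamma$ is reductive and Zariski-connected. Suppose that $\Gamma$ is virtually a product of two infinite groups. By Theorem~\ref{precise}, $L$ is then an almost direct product of two noncompact groups. Let $\h$ be the Lie algebra of the Zariski closure of $H$. It has the same derived algebra as $\mathrm{Lie}(H)$. So $\h\neq\g$, and $\h=\mathrm{Lie}(H)$ if $\h$ is simple.

We claim that $\g=\lie+\h$. After conjugating $L$ and $H$ separately, we may assume that both are stable under the same Cartan involution. A regular function on $G$ which is left $L$-invariant and right $H$-invariant is bounded, by cocompactness. It is then constant along the cosets of unipotent one-parameter subgroups, hence constant. In the compact real form of $G$, such functions separate the double cosets of the compact real forms of $L$ and of the Zariski closure of $H$. So there is a single double coset, which proves the claim.

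Suppose that $\g_\C$ is simple. By (i) and the assumption $r\geq 2$, we have $(\g_\C,\h_\C,\lie_\C)=(\mathfrak{sl}_{2n},\mathfrak{sp}_{2n},\mathfrak{gl}_{2n-1})$. The center of $L$ must be noncompact, which forces $\g=\mathfrak{sl}_{2n}(\R)$ and $\h=\mathfrak{sp}_{2n}(\R)$. But the spaces $\mathrm{SL}_{2n}/\mathrm{Sp}_{2n}$, for $n\geq 2$, have no compact quotients over $\R$ or over $\C$ \cite{Be1}.

Suppose that $\g$ is complex. Put $\lie'=\lie+i\lie$ and $\h'=\h+i\h$. The algebra $\lie'$ is the sum of two nonzero commuting subalgebras, so it is not simple, and it is proper. Either $\h'=\g$ or $(\g,\h')$ is one of the pairs in (i). In both cases $\h'$ is simple, so $\h$ is equal to $\h'$ or is a real form of it. The case $\h=\h'$ is excluded as above.

If $\h$ is a real form, then $\h'=\h+\mathfrak s_1$, where $\mathfrak s_1=\lie'\cap\h'$ is a proper reductive subalgebra of $\h'$. It follows that $\h'$ is the sum of $\mathfrak s_1$ and its conjugate with respect to $\h$. By (ii), $\h'=\mathfrak{so}_8$ and $\mathfrak s_1$ is simple. Since $\mathfrak{so}_8$ does not occur as $\mathfrak s_2$ in (i), we get $\h'=\g$. Then $\mathfrak s_1=\lie'$, which is not simple, a contradiction.
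\end{proof}

\begin{proof}[Proof of Corollary~\ref{dense}]
Let $G$ be simple and $H$ noncompact. If $r=0$, then $\Gamma$ is finite. If $r\geq 2$, its Zariski closure acts properly on $G/H$ by Theorem~\ref{standard}, and $G$ does not. So a Zariski-dense $\Gamma$ requires $r=1$.

If $\Gamma$ is Zariski-dense in $G_0\times G_0$, then $\overline L$ has two simple factors and $j=0$. The sum in Theorem~\ref{precise}(4) is then $1$, $2$, $1+\rk(G_0)$, or $2\rk(G_0)$. It must equal $\rk(G_0)$, which is impossible when $\rk(G_0)\geq 3$.
\end{proof}

\end{document}
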